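\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{times,fullpage}

\newcommand{\C}{{\mathbb C}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\sh}{{\mathscr H}}
\newcommand{\sr}{{\mathscr R}}
\newcommand{\sC}{{\mathscr C}}
\newcommand{\co}{{\mathcal O}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\di}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\dist}{{\rm dist}}
\newcommand{\red}{\hfill $\diamond$}

\theoremstyle{plain}
\newtheorem{thm}{\sc Theorem}
\newtheorem*{s-cor}{\sc Corollary}
\newtheorem{lem}{\sc Lemma}[section]
\newtheorem{prop}[lem]{\sc Proposition}
\theoremstyle{definition}
\newtheorem*{s-defn}{\sc Definition}
\newtheorem*{s-rmk}{\sc Remark}

\title{Bergman interpolation at the critical density\\ on Riemann surfaces of finite genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

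\begin{abstract}
We determine which weighted Bergman spaces of bounded geometry, on open Riemann surfaces of finite genus, have a complete interpolating sequence, that is, a Riesz basis of reproducing kernels. Such a sequence exists if and only if the ends of the surface have dimension less than one, in a sense determined by the metric. For plane domains we describe all complete interpolating sequences by a Muckenhoupt condition. In particular, the unweighted Bergman space of the complement of a uniformly perfect set $E$ has a Riesz basis of reproducing kernels exactly when the Assouad dimension of $E$ is less than one.
\end{abstract}

\section*{Introduction}

Interpolation theorems for Bergman spaces usually take the form of a strict inequality between a density and a critical value. Strictness reflects the absence of sequences that are interpolating and sampling at once. In his study of asymptotically flat surfaces, Varolin \cite{v} found that the inequality is strict at Euclidean ends, and pointed out that it can fail to be strict at cylindrical ends, by an example of Borichev and Lyubarskii \cite{bl}. We ask which geometries admit such critical sequences, and we answer the question for surfaces of finite genus, whose set of ends may be infinite.

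Let $Y$ be either a compact Riemann surface with a smooth conformal metric, or the Euclidean plane. Write $dA$ for its area form, $\Delta$ for its Laplacian and $D(x,R)$ for its metric disks. Let $\rho:Y\to[0,\infty)$ be a $1$-Lipschitz function such that
\[
X:=\{\rho>0\}
\]
is connected and non-compact. Put $E:=Y-X$, and equip $X$ with the complete conformal metric
\[
\omega:=\rho^{-2}dA.
\]
We consider weights $\vp\in\sC^2(X)$ for which there are constants $m,M>0$ with
\begin{equation}\label{hyp}
0\le\Delta\vp\le M\rho^{-2}
\qquad\text{and}\qquad
\int_X\big(|\nabla u|^2+u^2\Delta\vp\big)dA\ge m\int_Xu^2\omega
\end{equation}
for all real $u\in\sC^\infty_0(X)$. The second condition holds when $\Delta\vp\ge m\rho^{-2}$. It also holds for $\vp=0$ when $X$ satisfies Hardy's inequality.
\begin{enumerate}
\item[(a)] The Bergman space $\sh$ consists of the holomorphic $1$-forms $f$ on $X$ such that
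\[
\|f\|^2:=\int_X|f|^2e^{-\vp}dA=\int_X[f]^2\omega<+\infty,\qquad\text{where } [f]:=|f|\,e^{-\vp/2}\rho .
\]
When $Y=\C$ we identify $f\,dz$ with the function $f$.
\item[(b)] A set $\Gamma\subset X$ is a {\it complete interpolating sequence} if the restriction map $\sr_\Gamma$ is an isomorphism of $\sh$ onto the space $\ell^2(\Gamma)$ of data with $\sum_{\gamma\in\Gamma}[f](\gamma)^2<+\infty$.
\red
\end{enumerate}
We will see that $\sup_{\|f\|=1}[f](z)$ is bounded above and below on $X$. Hence (b) says that the normalized reproducing kernels at the points of $\Gamma$ form a Riesz basis, which is the formulation of Shapiro and Shields \cite{ss}.

\begin{s-defn}
A disk $D=D(x,R)$ is {\it admissible} if $x\in X$ and $R\ge\rho(x)$. The {\it dimension} $\dim\rho$ is the infimum of the numbers $s>0$ for which
\begin{equation}\label{dim}
\sup_{D\ \text{admissible}}\ \int_{D\cap X}\Big(\frac{\rho}{R}\Big)^s\omega<+\infty. \qquad\diamond
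\end{equation}
\end{s-defn}

Roughly speaking, \eqref{dim} says that a disk of radius $R$ contains at most $C(R/r)^s$ disjoint $\omega$-unit disks of size $r$. A cylindrical end has dimension $0$, the boundary of the Poincar\'e disk has dimension $1$, and a Euclidean end has dimension $2$. For $\rho=\dist(\cdot,E)$, condition \eqref{dim} is Aikawa's condition, which is closely tied to the Assouad dimension $\dim_AE$ (see \cite{lt} and Lemma \ref{dim-lem}).

Our main result is the following.

\begin{thm}\label{main}
Assume \eqref{hyp}. Then $\sh$ has a complete interpolating sequence if and only if $\dim\rho<1$.
\end{thm}

In particular, for a given metric the answer is the same for all weights satisfying \eqref{hyp}. The theorem is already surprising when there is no weight.

\begin{s-cor}
Let $E\subset\p_1$ be a uniformly perfect compact set with connected complement. The Bergman space of square-integrable holomorphic $1$-forms on $\p_1-E$ has a Riesz basis of reproducing kernels if and only if $\dim_AE<1$.
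\end{s-cor}

For compact $E\subset\C$ this is the classical space $A^2(\C-E)$. Thus the complement of the middle-thirds Cantor set has a Riesz basis of Bergman kernels. The complement of the four-corner Cantor set with ratio $r$ has one if and only if $r<1/4$.

For plane domains we also describe all the bases. Call $\Gamma$ {\it uniformly separated} if $|\gamma-\gamma'|\ge c\rho(\gamma)$ for some $c>0$ and all distinct $\gamma,\gamma'\in\Gamma$, and put
\[
d_\Gamma(z):=\min\big(1,\dist(z,\Gamma)/\rho(z)\big).
\]

\begin{thm}\label{char}
Let $Y=\C$ and assume \eqref{hyp}. Then $\Gamma\subset X$ is a complete interpolating sequence if and only if
\begin{enumerate}
\item[(i)] $\Gamma$ is uniformly separated, and
\item[(ii)] there is $G\in\co(X)$, with simple zeros on $\Gamma$ and no other zeros, such that $w:=|G|^2e^{-\vp}d_\Gamma^{-2}$ satisfies
\begin{equation}\label{A}
\int_{D\cap X}w\,dA\cdot\int_{D\cap X}\frac{\omega}{w}\le CR^2\quad\text{for all admissible }D=D(x,R).
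\end{equation}
\end{enumerate}
\end{thm}

\begin{s-rmk}
The spaces of \cite{v} are obtained by taking $E$ finite and trivializing the canonical bundle of $X$. In a coordinate centered at a puncture, $\rho\asymp|z|$ at a cylindrical end and $\rho\asymp|z|^2$ at a Euclidean end, and the curvature hypothesis of \cite{v} becomes $\Delta\vp\asymp\rho^{-2}$. Such a surface therefore has a complete interpolating sequence if and only if all of its ends are cylindrical.
\red
\end{s-rmk}

\begin{s-rmk}
Theorem \ref{main} gives new Fock spaces with Riesz bases. Fix $q>2$, let $S$ be the set of finite sums of distinct powers $q^k$, $k\ge0$, and put $\rho=1+\dist(\cdot,S)$ on $X=\C$. Then $\dim\rho=d:=\log2/\log q$, which can be any number in $(0,1)$. Every weight with $\Delta\vp=\rho^{-2}$ has a complete interpolating sequence, and $\int_{|z|<R}\Delta\vp\,dA\asymp R^d$ for large $R$. For the radial weight $(\log|z|)^2$, the largest one for which \cite{bl} finds a basis, this integral is comparable to $\log R$.
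\red
\end{s-rmk}

\begin{s-rmk}
We do not treat surfaces of infinite genus, or weights outside \eqref{hyp} such as $(\log|z|)^\beta$ on $\C$ with $\beta<2$. Nor do we characterize the interpolating sequences that are not complete.
\red
\end{s-rmk}

Most earlier results on this problem are negative. Seip showed that there are no complete interpolating sequences for the Bargmann--Fock space \cite{s1} or for the Bergman spaces of the disk \cite{s2}. The first result was extended to weights with $\Delta\vp\asymp1$ by Ortega-Cerd\`a and Seip \cite{os}, to weights with doubling Laplacian by Marco, Massaneda and Ortega-Cerd\`a \cite{mmo}, and to $\C^n$ by Gr\"ochenig, Haimi, Ortega-Cerd\`a and Romero \cite{ghor}. Isaev and Yulmukhametov \cite{iy} obtained related obstructions for bases of exponentials.

On the positive side, Borichev and Lyubarskii \cite{bl} proved that the Fock space with weight $(\log|z|)^\beta$, $\beta>1$, has a Riesz basis of kernels if and only if $\beta\le2$. The bases of such small spaces have been described by Belov, Mengestie and Seip \cite{bms}, by Baranov, Dumont, Hartmann and Kellay \cite{bdhk}, and recently by Kellay and Omari \cite{ko}; see also \cite{bbb}. These works concern radial weights or lacunary sequences. We know of no earlier example in an unweighted Bergman space, and of no earlier criterion for existence covering general non-radial weights or infinitely connected domains.

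Theorem \ref{char} is modelled on the description of Riesz bases of exponentials by Pavlov \cite{pav} and by Lyubarskii and Seip \cite{ls}, and its use of a generating function $G$ is standard. The main work is to construct $G$ when $\dim\rho<1$. On an infinitely connected domain one cannot simply prescribe the zeros of $G$, because of periods, and $|G|$ cannot be prescribed either. We let the space choose the size of $G$, using Rubio de Francia's iteration \cite{rdf}, and then build $G$ from peak functions by a coloring scheme reminiscent of Donaldson's \cite{don}.

Section \ref{background} collects local estimates, peak functions and facts about dimension. Theorem \ref{char} is proved in Section \ref{char-section}, and the planar case of Theorem \ref{main} in Section \ref{exist-section}. Section \ref{genus-section} treats compact $Y$ and proves the Corollary.

\section{Background}\label{background}

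Until Section \ref{genus-section} we take $Y=\C$. Connectedness of $X$ plays no role in the present section. Integrals over a disk are taken over its intersection with $X$, and $2D$ is the concentric disk of twice the radius. Implied constants never depend on the points, disks or functions being estimated. We write $B_z(t):=D(z,t\rho(z))$. Note that $\rho\asymp\rho(z)$ on $B_z(\frac12)$, and that $\rho\le2R$ on an admissible disk of radius $R$.

\subsection{Local estimates}

\begin{lem}\label{local}
Let $z\in X$ and $f\in\co(X)$.
\begin{enumerate}
\item[(a)] There is $h_z\in\co(B_z(\frac12))$ with $|\vp-2\,{\rm Re}\,h_z|\lesssim1$.
\item[(b)] $\sup_{B_z(1/4)}[f]^2\lesssim\int_{B_z(1/2)}[f]^2\omega$.
\item[(c)] If $f$ vanishes on $\Gamma$, then $[f](z)^2\lesssim d_\Gamma(z)^2\int_{B_z(1/2)}[f]^2\omega$.
\end{enumerate}
\end{lem}

\begin{proof}
The Green potential of $\Delta\vp$ in $B_z(\frac12)$ is bounded by \eqref{hyp}, which gives (a). Parts (b) and (c) are the Cauchy estimates for $fe^{-h_z}$ and its derivative.
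\end{proof}

If $\Gamma$ is uniformly separated, the disks $B_\gamma(\frac12)$ have bounded overlap, so $\sr_\Gamma$ is bounded. Integrating (c), we obtain for admissible $D$
\begin{equation}\label{divide}
\int_D[f]^2d_\Gamma^{-2}\omega\lesssim\int_{2D}[f]^2\omega\qquad\text{if }f|_\Gamma=0.
\end{equation}

Fix a maximal set $\{z_j\}\subset X$ for which the disks $B_{z_j}(\frac1{200})$ are disjoint, and put $\rho_j:=\rho(z_j)$. The disks $D_j:=B_{z_j}(\frac1{64})$ cover $X$, and the disks $B_{z_j}(\frac12)$ have bounded overlap. With standard cutoffs $\chi_j$, equal to $1$ on $D_j$ and supported in $B_{z_j}(\frac14)$, the smooth function $\tilde\rho:=\sum\rho_j\chi_j$ satisfies $\tilde\rho\asymp\rho$ and $|\Delta\log\tilde\rho|\lesssim\rho^{-2}$.

\subsection{Peak functions}
The next lemma is H\"ormander's estimate combined with the diamagnetic inequality.

\begin{lem}\label{dbar}
Let $\psi\in\sC^2(X)$ satisfy $\Delta\psi\ge\Delta\vp-\frac m2\rho^{-2}$. If $\int|g|^2\rho^2e^{-\psi}dA<+\infty$, then $\dbar U=g$ has a solution with
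\[
\int_X|U|^2e^{-\psi}dA\lesssim\int_X|g|^2\rho^2e^{-\psi}dA.
\]
\end{lem}

\begin{proof}
For $u\in\sC_0^\infty(X)$ put $Pu=\di u-\frac12u\,\di\psi$ and $Qu=\dbar u+\frac12u\,\dbar\psi$. Integration by parts gives $\int|Pu|^2=\int|Qu|^2+\frac14\int|u|^2\Delta\psi$. Since $\di|u|^2=\bar u\,Pu+u\,\overline{Qu}$, we also have $|\nabla|u||\le|Pu|+|Qu|$. Therefore
\[
4\int|Pu|^2dA\ge\int\Big(|\nabla|u||^2+\tfrac12|u|^2\Delta\psi\Big)dA\ge\frac m4\int|u|^2\omega,
\]
by \eqref{hyp} applied to the Lipschitz function $|u|$. As $-P$ is the formal adjoint of $e^{-\psi/2}\dbar e^{\psi/2}$, the lemma follows from the Hahn--Banach theorem.
\end{proof}

\begin{lem}\label{peak}
There is $\ve_0\in(0,1]$ with the following property. For $0<\ve\le\ve_0$ and $\zeta\in X$ there is $p_\zeta\in\co(X)$ such that $[p_\zeta](\zeta)=1$ and
\[
\int_X[p_\zeta]^2\,Q_\zeta\,\omega\le C_\ve,\qquad\text{where}\quad Q_\zeta(z):=\Big(\frac{\rho(\zeta)}{\rho(z)}\Big)^\ve\Big(1+\frac{|z-\zeta|}{\rho(\zeta)}\Big)^4.
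\]
\end{lem}

\begin{proof}
Put $L=\log(1+|z-\zeta|^2/\rho(\zeta)^2)$. A computation gives $\Delta(L^2)\le16/(\rho(\zeta)^2+|z-\zeta|^2)\le32\rho^{-2}$. So Lemma \ref{dbar} applies to
\[
\psi=\vp+\ve\log\frac{\tilde\rho}{\rho(\zeta)}-\ve L^2
\]
when $\ve$ is small. Let $\chi$ be a standard cutoff, equal to $1$ on $B_\zeta(\frac18)$ and supported in $B_\zeta(\frac14)$. Solve $\dbar U=e^{h_\zeta}\dbar\chi/(z-\zeta)$ with $\int|U|^2e^{-\psi}dA\lesssim1$. The function
\[
p=\big(\chi e^{h_\zeta}-(z-\zeta)U\big)/\rho(\zeta)
\]
is holomorphic, and $[p](\zeta)\asymp1$. It satisfies the integral estimate because $e^{\ve L^2}$ dominates every power of $1+|z-\zeta|/\rho(\zeta)$. It remains to normalize $p$.
\end{proof}

Since $\rho(z)\le\rho(\zeta)+|z-\zeta|$, we have
\begin{equation}\label{Q}
Q_\zeta(z)\ge\max\Big\{\Big(1+\frac{|z-\zeta|}{\rho(\zeta)}\Big)^3,\ \Big(\frac{\rho(\zeta)}{\rho(z)}\Big)^\ve\Big\},
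\end{equation}
and $Q_\zeta\asymp Q_\zeta(z)$ on $B_z(\frac12)$. In particular $\|p_\zeta\|\asymp1$, and
\begin{equation}\label{kernel}
\sup_{\|f\|=1}[f](z)\asymp1\qquad(z\in X).
\end{equation}

\subsection{Dimension}
We begin with a standard hole-filling argument.

\begin{lem}\label{hole}
Let $\nu$ be a measure on $X$ that is finite on bounded sets. Suppose that, for some $c\in(0,1)$, every admissible $D=D(x,R)$ satisfies $\nu(D)\lesssim\nu(D\cap\{\rho>cR\})$. Then there is $\kappa>0$ such that $\int_D(R/\rho)^\kappa d\nu\lesssim\nu(2D)$ for all admissible $D$.
\end{lem}

\begin{proof}
Let $S_r=\{z\in X\,;\ \rho(z)\le r,\ |z-x|<R+r\}$. Cover $S_r$, with bounded overlap, by disks of radius $r$ centered in $S_r$. These disks are admissible, and their points in $X$ lie in $S_{2r}$. Hence
\[
\nu(S_{cr})\le\nu(S_r)\le C\big(\nu(S_{2r})-\nu(S_{cr})\big),
\]
so that $\nu(S_{cr})\le\frac{C}{C+1}\nu(S_{2r})$. Iteration gives $\nu(S_r)\lesssim(r/R)^{2\kappa}\nu(2D)$ for $r\le R$ and some $\kappa>0$. Now sum over dyadic $r$.
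\end{proof}

\begin{lem}\label{dim-lem}
We have $\dim\rho<1$ if and only if
\begin{equation}\label{length}
\int_D\rho^{-1}dA\lesssim R\quad\text{for all admissible }D.
\end{equation}
In this case $E$ has zero area, and for some $c>0$ the set $D^+:=D\cap\{\rho>cR\}$ has at least half the area of $D$. If $\rho=\dist(\cdot,E)$, then $\dim\rho<1$ if and only if $\dim_AE<1$.
\end{lem}

\begin{proof}
Clearly \eqref{dim} with $s<1$ implies \eqref{length}. Assume \eqref{length}. On a ray from a point of $X$, the integral of $\rho^{-1}$ up to the first point of $E$ diverges. So almost every such ray misses $E$, and $E$ has zero area. By Chebyshev's inequality, $D\cap\{\rho\le cR\}$ has area $\lesssim cR^2$, which gives the claim about $D^+$. Thus $\nu=\rho^{-1}dA$ satisfies $\nu(D)\lesssim R\lesssim\nu(D^+)$, and Lemma \ref{hole} gives \eqref{dim} with $s=1-\kappa$.

Now let $\rho=\dist(\cdot,E)$. If $\dim_AE<t<1$, then $D\cap\{\rho\le r\}$ has area $\lesssim r^2(R/r)^t$ for $r\le2R$, and \eqref{length} follows by summing over dyadic $r$. Conversely, \eqref{dim} with $s<1$ shows that this set has area $\lesssim r^{2-s}R^s$, because $E$ has zero area. An $r$-separated subset of $E$ in a disk of radius $R\ge r$ therefore has $\lesssim(R/r)^s$ points, so $\dim_AE\le s$.
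\end{proof}

\section{Complete interpolating sequences in plane domains}\label{char-section}

In this section we prove Theorem \ref{char}. Given $G$ and $\Gamma$, we extend $w$ to $\Gamma$ by continuity, so that $w(\gamma)=|G'(\gamma)|^2\rho(\gamma)^2e^{-\vp(\gamma)}$. We write
\[
W:=w\,dA\quad\text{and}\quad V:=w^{-1}\omega.
\]
Condition \eqref{A} then reads $W(D)V(D)\lesssim R^2$.

\subsection{Sufficiency}
Assume (i) and (ii).

\subsubsection{\sf Regularity of $w$}
First, $w\asymp w(z)$ on $B_z(\frac18)$. Indeed, in $B_z(\frac12)$ write
\[
Ge^{-h_z}=e^{g}\prod_{\gamma\in B_z(1/2)}\frac{\cdot-\gamma}{\rho(z)}.
\]
By separation, the modulus of the product is comparable to $d_\Gamma$ on $B_z(\frac14)$, so $w\asymp|e^g|^2$ there. By \eqref{A}, the averages of $|e^g|^2$ and $|e^{-g}|^2$ over $B_z(\frac14)$ have bounded product. The claim follows from the sub-mean value inequality.

Next, by the Cauchy--Schwarz inequality,
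\begin{equation}\label{CS}
\int_D\rho^{-1}dA\le\big(W(D)V(D)\big)^{1/2}\lesssim R,
\end{equation}
so Lemma \ref{dim-lem} applies. In the same way,
\[
W(D^+)V(D^+)\ge\Big(\int_{D^+}\rho^{-1}dA\Big)^2\gtrsim R^2\gtrsim W(D)V(D).
\]
Hence $W(D)\lesssim W(D^+)$ and $V(D)\lesssim V(D^+)$. By Lemma \ref{hole} there is $\kappa>0$ with
\begin{equation}\label{improve}
\int_D(R/\rho)^\kappa dW\lesssim W(2D)\quad\text{and}\quad\int_D(R/\rho)^\kappa dV\lesssim V(2D).
\end{equation}
In particular, $W(D(x,R))\to\infty$ as $R\to\infty$.

\subsubsection{\sf Surjectivity}
Let $(a_\gamma)$ be finitely supported data, and put $c_\gamma=|a_\gamma|e^{-\vp(\gamma)/2}\rho(\gamma)$. The function
\[
f(z)=G(z)\sum_\gamma\frac{a_\gamma}{G'(\gamma)(z-\gamma)}
\]
interpolates the data. It suffices to prove that $\|f\|^2\lesssim\sum c_\gamma^2$.

We have $|a_\gamma/G'(\gamma)|=c_\gamma w(\gamma)^{-1/2}$ and $d_\Gamma(z)/|z-\gamma|\lesssim1/(\rho(\gamma)+|z-\gamma|)$. For $R\in2^{\mathbb Z}$ put
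\[
\Gamma_R(z)=\{\gamma\,;\ R/2<\rho(\gamma)+|z-\gamma|\le R\},\qquad S_R(z)=\frac1R\sum_{\gamma\in\Gamma_R(z)}c_\gamma w(\gamma)^{-1/2}.
\]
Then $\|f\|^2\lesssim\int(\sum_RS_R)^2dW$. The set $\Gamma_R(z)$ is empty unless $R\ge\rho(z)$, so
\[
\Big(\sum_RS_R(z)\Big)^2\lesssim\sum_R\Big(\frac R{\rho(z)}\Big)^\kappa S_R(z)^2.
\]
By separation, the regularity of $w$ and \eqref{improve},
\[
\sum_{\gamma\in\Gamma_R(z)}\frac1{w(\gamma)}\Big(\frac R{\rho(\gamma)}\Big)^\kappa\lesssim\int_{D(z,2R)}(R/\rho)^\kappa dV\lesssim V(D(z,4R)).
\]
The Cauchy--Schwarz inequality therefore gives
\[
S_R(z)^2\lesssim\sum_{\gamma\in\Gamma_R(z)}c_\gamma^2\Big(\frac{\rho(\gamma)}R\Big)^\kappa\frac{V(D(\gamma,5R))}{R^2}.
\]
Integrating, and using \eqref{improve} and \eqref{A}, we obtain
\[
\|f\|^2\lesssim\sum_\gamma c_\gamma^2\sum_{R\ge\rho(\gamma)}\Big(\frac{\rho(\gamma)}R\Big)^\kappa\frac{V(D(\gamma,5R))}{R^2}\int_{D(\gamma,R)}(R/\rho)^\kappa dW\lesssim\sum_\gamma c_\gamma^2.
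\]

\subsubsection{\sf Injectivity}
Let $f\in\sh$ vanish on $\Gamma$, and put $u=f/G\in\co(X)$. By \eqref{divide}, $u\in L^2(W)$. For admissible $D$ we thus have
\begin{equation}\label{uL1}
\int_D|u|\rho^{-1}dA\le\|u\|_{L^2(W)}V(D)^{1/2}<+\infty.
\end{equation}
Since $E$ has zero area, $u$ is a locally integrable function on $\C$. The Lipschitz cutoffs $\chi_r=\min(1,(\rho/r-1)_+)$ vanish near $E$, and $|\nabla\chi_r|\le2\rho^{-1}\mathbf 1_{\{r\le\rho\le2r\}}$. For $\eta\in\sC_0^\infty(\C)$, \eqref{uL1} gives
\[
\int u\,\dbar\eta\,dA=\lim_{r\to0}\int u\chi_r\dbar\eta\,dA=-\lim_{r\to0}\int u\eta\,\dbar\chi_r\,dA=0.
\]
So $u$ extends to an entire function. By the mean value property, \eqref{uL1} and \eqref{A},
\[
|u(x)|\lesssim\|u\|_{L^2(W)}\frac{V(D(x,R))^{1/2}}{R}\lesssim\frac{\|u\|_{L^2(W)}}{W(D(x,R))^{1/2}}.
\]
Letting $R\to\infty$, we get $u=0$. Thus $\Gamma$ is a complete interpolating sequence.

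\subsection{Necessity}
Let $\Gamma$ be a complete interpolating sequence. Choose $g_\gamma\in\sh$ vanishing on $\Gamma-\{\gamma\}$, with $[g_\gamma](\gamma)=1$. Then
\begin{equation}\label{riesz}
\Big\|\sum c_\gamma g_\gamma\Big\|^2\asymp\sum|c_\gamma|^2.
\end{equation}

\begin{lem}\label{net}
The set $\Gamma$ is uniformly separated. Moreover, for every $\zeta\in X$ there is $\gamma\in\Gamma$ with $|\gamma-\zeta|\lesssim\rho(\zeta)$ and $\rho(\gamma)\asymp\rho(\zeta)$.
\end{lem}

\begin{proof}
The function $\rho(\gamma)g_\gamma e^{-h_\gamma}$ is bounded on $B_\gamma(\frac14)$, and bounded below at $\gamma$. So it has no zeros in $B_\gamma(c)$ for some fixed $c>0$, which is separation. Next, $\sum_\gamma[p_\zeta](\gamma)^2\asymp\|p_\zeta\|^2\asymp1$, while Lemmas \ref{local} and \ref{peak} give $\sum_\gamma[p_\zeta](\gamma)^2Q_\zeta(\gamma)\lesssim1$. Hence $Q_\zeta(\gamma)\lesssim1$ for some $\gamma$, and we conclude by \eqref{Q}.
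\end{proof}

\subsubsection{\sf The generating function}
Fix $\gamma_0\in\Gamma$ and put $G=(z-\gamma_0)g_{\gamma_0}$. If $G(\zeta)=0$, then $G/(z-\zeta)$ belongs to $\sh$ and vanishes on $\Gamma-\{\zeta\}$. Since $\sr_\Gamma$ is injective, $\zeta\in\Gamma$ and $G'(\zeta)\neq0$. It follows that
\[
g_\gamma=b_\gamma\frac G{z-\gamma}
\]
for some constants $b_\gamma\neq0$. Put $\mu_\gamma=|b_\gamma|^2$, $\mu=\sum\mu_\gamma\delta_\gamma$ and $w_0=|G|^2e^{-\vp}$.

We claim that for every disk $D=D(x,R)$,
\begin{equation}\label{two}
\mu(D)\int_Dw_0\,dA\lesssim R^2.
\end{equation}
Let $S\subset\Gamma\cap D$ be finite, and put
\[
f_1=\sum_{\gamma\in S}\mu_\gamma\frac G{z-\gamma},\qquad f_2=\sum_{\gamma\in S}(\gamma-x)\mu_\gamma\frac G{z-\gamma}.
\]
By \eqref{riesz}, $\|f_1\|^2\lesssim\mu(S)$ and $\|f_2\|^2\lesssim R^2\mu(S)$. But $(z-x)f_1-f_2=\mu(S)G$. Integrating the square of this identity over $D$ gives $\mu(S)^2\int_Dw_0\,dA\lesssim R^2\mu(S)$, and \eqref{two} follows.

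\subsubsection{\sf The Muckenhoupt condition}
By \eqref{kernel} and \eqref{riesz} we have $\sum_\gamma[g_\gamma]^2\asymp1$, that is,
\[
\frac1{w_0(z)}\asymp\rho(z)^2\sum_\gamma\frac{\mu_\gamma}{|z-\gamma|^2}\qquad(z\notin\Gamma).
\]
Since $d_\Gamma(z)/|z-\gamma|\le2/(\rho(z)+|z-\gamma|)$, it follows that
\[
\frac1{w(z)}\lesssim P(z)\lesssim\frac1{w_0(z)},\qquad\text{where}\quad P(z):=\rho(z)^2\sum_\gamma\frac{\mu_\gamma}{(\rho(z)+|z-\gamma|)^2}.
\]
Clearly $P(z)\asymp P(z')$ whenever $|z-z'|\lesssim\rho(z)\asymp\rho(z')$.

By the maximum principle for $g_\gamma e^{-h_\gamma}$, there is a point $z\in\di B_\gamma(\frac14)$ with $[g_\gamma](z)\gtrsim1$. This means that $\mu_\gamma w_0(z)\gtrsim1$, so $P(\gamma)\asymp P(z)\lesssim\mu_\gamma$. Thus $1/w(\zeta)\lesssim\mu_\gamma$ whenever $\zeta$ and $\gamma$ are related as in Lemma \ref{net}. The points $\zeta$ related to a given $\gamma$ form a set of bounded $\omega$-area. Hence, for admissible $D=D(x,R)$,
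\[
V(D)\lesssim\mu(D(x,CR)).
\]
On the other hand, \eqref{divide} gives $W(D)\lesssim\int_{2D}w_0\,dA$. Now \eqref{two} implies \eqref{A}, and Theorem \ref{char} is proved.
\qed

\section{Existence in plane domains}\label{exist-section}

We now prove Theorem \ref{main} for $Y=\C$. If there is a complete interpolating sequence, then $\dim\rho<1$ by Theorem \ref{char}, \eqref{CS} and Lemma \ref{dim-lem}.

Conversely, assume \eqref{dim} with some $s<1$. We shall construct $\Gamma$ and $G$ as in Theorem \ref{char}. Fix $\tau>0$ with $1-2\tau\ge s$ and $3\tau\le\ve_0$. Let $p_j:=p_{z_j}$ be the peak functions of Lemma \ref{peak} for $\ve=3\tau$, and put
\[
R_{ij}:=\rho_i+\rho_j+|z_i-z_j|,\qquad P_{ij}:=\sup_{B_{z_i}(1/4)}[p_j].
\]
By \eqref{dim}, $\sum_{i\,;\,R_{ij}\le R}(\rho_i/R)^s\lesssim1$. Summing over dyadic $R$, we get
\begin{equation}\label{count}
\sum_i\Big(\frac{\rho_i}{R_{ij}}\Big)^a\Big(\frac{\rho_j}{R_{ij}}\Big)^\tau\lesssim1\qquad\text{for }a\ge s.
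\end{equation}
Lemmas \ref{local} and \ref{peak} give
\begin{equation}\label{Pij}
\sum_iP_{ij}^2\Big(\frac{\rho_j}{\rho_i}\Big)^{3\tau}\Big(\frac{R_{ij}}{\rho_j}\Big)^4\lesssim1.
\end{equation}

\subsection{The size of the generating function}

\begin{prop}\label{majorant}
There are positive numbers $m_i$ such that, for every $i$ and every set $J$ of indices,
\begin{align}
\sum_{j\in J}P_{ij}m_j&\le C_0\,m_i\,\sup_{j\in J}\frac{\rho_j}{R_{ij}},\label{m1}\\
\sum_j\frac{\rho_i}{R_{ij}}\Big(\frac{R_{ij}}{\rho_j}\Big)^\tau m_j^2&\le C_0\,m_i^2.\label{m2}
\end{align}
\end{prop}

\begin{proof}
Consider the nonnegative matrices
\[
A_{ij}=P_{ij}^2\Big(\frac{R_{ij}}{\rho_j}\Big)^3\Big(\frac{R_{ij}}{\rho_i}\Big)^\tau,\qquad B_{ij}=\frac{\rho_i}{R_{ij}}\Big(\frac{R_{ij}}{\rho_j}\Big)^\tau.
\]
By \eqref{Pij} and \eqref{count},
\begin{align*}
\sum_i\Big(\frac{\rho_j}{\rho_i}\Big)^{2\tau}A_{ij}&=\sum_iP_{ij}^2\Big(\frac{\rho_j}{\rho_i}\Big)^{3\tau}\Big(\frac{R_{ij}}{\rho_j}\Big)^{3+\tau}\lesssim1,\\
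\sum_i\Big(\frac{\rho_j}{\rho_i}\Big)^{2\tau}B_{ij}&=\sum_i\Big(\frac{\rho_i}{R_{ij}}\Big)^{1-2\tau}\Big(\frac{\rho_j}{R_{ij}}\Big)^{\tau}\lesssim1.
\end{align*}
Thus $T=A+B$ is bounded on the space of sequences with norm $\sum_i|x_i|\rho_i^{-2\tau}$. Let $e$ be a coordinate vector, and put
\[
x=\sum_{k\ge0}(2\|T\|)^{-k}T^ke.
\]
All the entries of $x$ are positive, and $Tx\le2\|T\|x$ entrywise. Put $m_i=\sqrt{x_i}$. Then \eqref{m2} holds. By the Cauchy--Schwarz inequality,
\[
\Big(\sum_{j\in J}P_{ij}m_j\Big)^2\le\sum_jA_{ij}x_j\cdot\sum_{j\in J}\Big(\frac{\rho_j}{R_{ij}}\Big)^3\Big(\frac{\rho_i}{R_{ij}}\Big)^\tau.
\]
Together with \eqref{count} for $a=1$, this gives \eqref{m1}.
\end{proof}

\subsection{A function of that size}

\begin{prop}\label{G0}
There is $G_0\in\co(X)$ such that, for all $i$,
\[
\sup_{B_{z_i}(1/4)}[G_0]\lesssim m_i\quad\text{and}\quad[G_0](z_i)\gtrsim m_i.
\]
\end{prop}

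\begin{proof}
Let $L=2C_0$, where we may assume $C_0\ge1$. Each index $i$ has a bounded number of neighbors $j$ with $R_{ij}<L\min(\rho_i,\rho_j)$. So we can split the indices into classes $\Lambda_1,\dots,\Lambda_n$, in each of which distinct indices satisfy $R_{ij}\ge L\min(\rho_i,\rho_j)$. Put $\eta_k=(8C_0)^{-k}$. We look for $G_0=F_n$, where $F_0=0$ and
\[
F_k=F_{k-1}+\eta_k\sum_{j\in\Lambda_k}\sigma_jm_jp_j,\qquad\sigma_j=\pm1.
\]
By \eqref{m1}, these series converge locally uniformly and the upper bound holds for any choice of signs.

We claim that the signs in $\Lambda_k$ can be chosen so that $[F_k](z_i)\ge\eta_km_i/2$ for all $i\in\Lambda_k$. Suppose first that $\Lambda_k$ is finite, and treat its elements in order of decreasing $\rho_i$. When we reach $i$, one of the two choices of $\sigma_i$ makes the partial sum $F$ satisfy $[F](z_i)\ge\eta_km_i$. Every later index $j$ has $\rho_j/R_{ij}\le1/L$. By \eqref{m1}, the later terms together change $[F](z_i)$ by at most $\eta_km_i/2$. For infinite $\Lambda_k$, exhaust it by finite sets and pass to a subsequence along which each sign is eventually constant. This proves the claim.

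Finally, the classes after $\Lambda_k$ change the value at $z_i$ by at most $C_0m_i\sum_{l>k}\eta_l\le\eta_km_i/4$.
\end{proof}

Let $(a_\nu)$ be the zeros of $G_0$, repeated according to multiplicity, and let $Z_i=\{\nu\,;\ a_\nu\in B_{z_i}(\frac18)\}$. Apply Jensen's formula to $\rho_iG_0e^{-h_{z_i}}/m_i$, divide out the zeros in $Z_i$, and use Harnack's inequality. We find that $\#Z_i\lesssim1$ and
\begin{equation}\label{factor}
[G_0](z)\asymp m_i\prod_{\nu\in Z_i}\frac{|z-a_\nu|}{\rho_i}\qquad(z\in D_i).
\end{equation}
Hence there is $c_0\in(0,\frac1{20})$ such that each $D_i$ contains a point $\zeta_i$ with $|\zeta_i-a_\nu|\ge c_0\rho(\zeta_i)$ for all $\nu$. Moreover, by \eqref{length},
\begin{equation}\label{zeros}
\sum_{|a_\nu-z|\le r}\rho(a_\nu)\lesssim r\qquad(z\in X,\ r\ge c_0\rho(z)).
\end{equation}

\subsection{Separating the zeros}
Let $0<t\le c_0/4$ be a small number, to be fixed shortly. Choose points $\gamma_\nu\in B_{a_\nu}(t)$ one after another. Only a bounded number of earlier points lie near $a_\nu$, so by comparing areas we can keep $\gamma_\nu$ at distance $\gtrsim t\rho(a_\nu)$ from all of them. Then $\Gamma:=\{\gamma_\nu\}$ is uniformly separated. Put
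\[
\pi_\nu(z)=\frac{z-\gamma_\nu}{z-a_\nu}.
\]

Let $z,z'\in X$, and put $R=\rho(z)+\rho(z')+|z-z'|$. Consider those $\nu$ for which $|z-a_\nu|\ge c_0\rho(z)$ and $|z'-a_\nu|\ge c_0\rho(z')$. For these, $\pi_\nu(z)$ and $\pi_\nu(z')$ lie within $\frac12$ of $1$, so
\[
\Big|\log\frac{\pi_\nu(z)}{\pi_\nu(z')}\Big|\le2t\rho(a_\nu)\Big|\frac1{z-a_\nu}-\frac1{z'-a_\nu}\Big|.
\]
For $|a_\nu-z|\le2R$ we estimate the two fractions separately, and apply \eqref{zeros} on dyadic annuli about $z$ and about $z'$. For $|a_\nu-z|>2R$ their difference is $\lesssim R/|z-a_\nu|^2$, and we apply \eqref{zeros} again. The sum over the indices considered therefore satisfies
\begin{equation}\label{distort}
\sum_\nu\Big|\log\frac{\pi_\nu(z)}{\pi_\nu(z')}\Big|\le C_1t\Big(1+\log\frac{R}{\rho(z)}+\log\frac R{\rho(z')}\Big),
\end{equation}
with $C_1$ independent of $t$. We now fix $t$ so that $2C_1t\le\tau$. From here on, constants may depend on $t$.

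Let $\zeta_*$ be one of the points $\zeta_i$. By \eqref{distort}, the product $\Pi(z)=\prod_\nu\pi_\nu(z)/\pi_\nu(\zeta_*)$ defines a meromorphic function on $X$. The function
\[
G:=G_0\Pi
\]
is holomorphic, with simple zeros on $\Gamma$ and no others. The numbers $\Pi_i:=|\Pi(\zeta_i)|$ satisfy
\begin{equation}\label{Pi}
\frac{\Pi_j^2}{\Pi_i^2}\lesssim\Big(\frac{R_{ij}}{\rho_i}\Big)^\tau\Big(\frac{R_{ij}}{\rho_j}\Big)^\tau.
\end{equation}
By \eqref{distort} again, the product of the factors with $\nu\notin Z_i$ has modulus comparable to a constant on $D_i$. By separation, $\prod_{\nu\in Z_i}|z-\gamma_\nu|/\rho_i\asymp d_\Gamma(z)$ on $D_i$. So \eqref{factor} gives
\[
w\asymp\frac{m_i^2\,\Pi_i^2}{\rho_i^2}\quad\text{on }D_i.
\]

\subsection{Verification of the Muckenhoupt condition}
Let $D=D(x,R)$ be admissible, and let $I$ be the set of indices for which $D_i$ meets $D$. For $i,j\in I$ we have $R_{ij}\lesssim R$. Hence \eqref{m2} gives
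\[
\sum_{j\in I}\Big(\frac R{\rho_j}\Big)^\tau m_j^2\lesssim\frac R{\rho_i}\,m_i^2\qquad(i\in I).
\]
Using \eqref{Pi}, then this inequality, and finally \eqref{dim}, we obtain
\begin{align*}
W(D)V(D)&\lesssim\sum_{i,j\in I}m_j^2\,\Pi_j^2\,\frac{\rho_i^2}{m_i^2\,\Pi_i^2}
\lesssim\sum_{i\in I}\frac{\rho_i^2}{m_i^2}\Big(\frac R{\rho_i}\Big)^\tau\sum_{j\in I}\Big(\frac R{\rho_j}\Big)^\tau m_j^2\\
&\lesssim R^2\sum_{i\in I}\Big(\frac{\rho_i}R\Big)^{1-\tau}\lesssim R^2.
\end{align*}
By Theorem \ref{char}, $\Gamma$ is a complete interpolating sequence. This proves Theorem \ref{main} for $Y=\C$.
\qed

\section{Surfaces of finite genus}\label{genus-section}

Now let $Y$ be compact, so that $E\neq\emptyset$. Multiplying $\rho$ by a small constant changes neither the hypotheses nor the conclusion. We may thus assume that $\rho$ is $1$-Lipschitz in each chart of a fixed finite atlas, and that each disk $B_z(1)$ lies well inside a chart.

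Lemma \ref{local} is local, so it remains valid. Lemmas \ref{hole} and \ref{dim-lem} hold with the same proofs for geodesic disks of small radius. (The vanishing of the area of $E$ propagates from disk to disk.) Each integral in the proof of Lemma \ref{dbar} is conformally invariant. That lemma therefore holds on $X$, with $U$ a $(1,0)$-form and $g$ a $2$-form.

\subsection{Peak forms}

\begin{lem}\label{peak-X}
If $\zeta\in X$ and $\rho(\zeta)$ is small enough, there is $f_\zeta\in\sh$ such that $[f_\zeta](\zeta)\asymp\|f_\zeta\|\asymp1$ and, for all $L\ge1$,
\[
\int_{X-N_L}[f_\zeta]^2\omega\lesssim L^{-\ve_0}+\rho(\zeta)^3,\qquad N_L:=B_\zeta(L)\cap\{\rho\ge\rho(\zeta)/L\}.
\]
\end{lem}

\begin{proof}
We may assume that the charts of the atlas are disks $\{|z|<3\}$, and that $|z(\zeta)|<1$ in one of them. Consider the planar data $\vp$ and $\rho'=\min(\rho,3-|z|)$, the latter extended by $0$. They satisfy \eqref{hyp}, by the hypothesis on $X$ and Hardy's inequality in the disk. Let $p_\zeta$ be the corresponding peak function for $\ve=\ve_0$. Let $\chi$ be a fixed cutoff, supported in the chart and equal to $1$ for $|z|\le2$.

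By \eqref{Q} and Lemma \ref{dbar}, we can solve $\dbar U=\dbar\chi\wedge p_\zeta dz$ on $X$ with $\|U\|^2\lesssim\rho(\zeta)^3$. The form $U$ is holomorphic near $\zeta$. By Lemma \ref{local} and \eqref{Q}, the form $f_\zeta=\chi p_\zeta dz-U$ has the stated properties.
\end{proof}

Thus \eqref{kernel} holds near $E$. Since $\omega$ has infinite area there, $\sh$ is infinite-dimensional. Given $\zeta\in X$, some nonzero $f\in\sh$ therefore vanishes at $\zeta$ to an order $k$ larger than twice the genus. Multiply $f$ by a meromorphic function on $Y$ whose only pole is at $\zeta$ and has order $k$. The result is an element of $\sh$ that does not vanish at $\zeta$. By compactness, \eqref{kernel} holds on all of $X$.

\subsection{Necessity}
Let $\Gamma$ be a complete interpolating sequence, with $g_\gamma$ as in \eqref{riesz}. As in Lemma \ref{net}, $\Gamma$ is uniformly separated. If $L$ is a large constant and $\rho(\zeta)$ is small, Lemma \ref{peak-X} shows that some disk $B_\gamma(\frac12)$ meets $N_L$; otherwise $\sum_\gamma[f_\zeta](\gamma)^2$ would be too small. So the second assertion of Lemma \ref{net} holds whenever $\rho(\zeta)$ is small. To prove \eqref{length}, it therefore suffices to show that
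\begin{equation}\label{trace}
\sum_{\gamma\in\Gamma\cap D}\rho(\gamma)\lesssim R
\end{equation}
for admissible disks $D=D(x,R)$ of small radius.

By the Riemann--Roch theorem, each point of $Y$ has a neighborhood in which some meromorphic function $t$ on $Y$ is a coordinate, where $t$ has a single pole, lying in $X-\Gamma$. Finitely many such neighborhoods cover $Y$. We may thus assume that $t$ is a uniformly bi-Lipschitz coordinate on $2D$, and that its pole has bounded order $n$.

The forms $(t-t(\gamma))g_\gamma$ vanish on $\Gamma$. A linear combination of them with no pole belongs to $\sh$, and is therefore zero. Hence {\it these forms span a space of dimension at most $n$.}

Let $S\subset\Gamma\cap D$ be finite. For $\gamma\in S$, use the maximum principle to choose $\xi_\gamma\in\di B_\gamma(\frac18)$ with $[g_\gamma](\xi_\gamma)\gtrsim1$. Let $H_{\gamma'\gamma}$ be the coefficient of $g_\gamma$ at $\xi_{\gamma'}$ in the coordinate $t$, multiplied by $(\rho e^{-\vp/2})(\xi_{\gamma'})$. By \eqref{riesz}, separation and Lemma \ref{local}, the matrix $H$ has bounded operator norm. The matrix
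\[
N_{\gamma'\gamma}=\big(t(\xi_{\gamma'})-t(\gamma)\big)H_{\gamma'\gamma}
=\big(t(\xi_{\gamma'})-t(x)\big)H_{\gamma'\gamma}-H_{\gamma'\gamma}\big(t(\gamma)-t(x)\big)
\]
then has norm $\lesssim R$ and rank at most $n$. Its diagonal entries satisfy $|N_{\gamma\gamma}|\gtrsim\rho(\gamma)$. Since $\sum|N_{\gamma\gamma}|$ is at most the trace norm of $N$, we get $\sum_{\gamma\in S}\rho(\gamma)\lesssim nR$. This proves \eqref{trace}, and so $\dim\rho<1$.

\subsection{Sufficiency}
Assume $\dim\rho<1$. We transplant the planar theorem to the ends of $X$, and then change finitely many points.

\subsubsection{\sf Planar models of the ends}
Since $\rho^{-1}$ is integrable on $X$ and $E$ has zero area, almost every small circle about a point of $E$ misses $E$. So $E$ is a finite disjoint union of totally disconnected compact sets $E_k$, each contained in a chart. Choose smooth cutoffs $\theta_k$, equal to $1$ near $E_k$, with disjoint supports contained in these charts. In the coordinate of the $k$-th chart define, on $X_k:=\C-E_k$,
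\[
\rho^{(k)}(z):=\inf_{\zeta\in\operatorname{supp}\theta_k}\big(\rho(\zeta)+|z-\zeta|\big),\qquad
\vp^{(k)}:=\theta_k\vp+C\big(\log(2+|z|^2)\big)^2.
\]
On $\operatorname{supp}\theta_k$ we have $\rho^{(k)}=\rho$, and $\vp^{(k)}-\vp$ is bounded. Outside any neighborhood of $E_k$ we have $\rho^{(k)}\asymp1+|z|$. It follows that $\dim\rho^{(k)}<1$.

For large $C$ we have $(1+|z|)^{-2}\le\Delta\vp^{(k)}\lesssim(\rho^{(k)})^{-2}$ on $X_k$, and $\Delta\vp^{(k)}\ge\Delta\vp$ near $E_k$. The integral inequality in \eqref{hyp} holds for the model. To see this, split $u$ with a cutoff supported in the interior of $\{\theta_k=1\}$ and equal to $1$ near $E_k$. Use \eqref{hyp} on $X$ for the part near $E_k$, and the lower bound for $\Delta\vp^{(k)}$ for the other part and for the cutoff errors.

By Section \ref{exist-section}, the model space $\sh_k$ has a complete interpolating sequence $\Gamma_k$. Let $\Gamma\subset X$ consist of the points $\gamma\in\Gamma_k$, for all $k$, such that $\theta_k\equiv1$ on the model disk $B_\gamma(\frac12)$. For all but finitely many of the remaining points of $\Gamma_k$, the function $\theta_k$ vanishes on that disk.

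\subsubsection{\sf The restriction map is Fredholm}
The map $\sr_\Gamma$ is bounded by separation. Let $f\in\sh$, regarded as a function in each chart. Solve $\dbar U_k=f\dbar\theta_k$ in $X_k$ by Lemma \ref{dbar}. Then $F_k=\theta_kf-U_k\in\sh_k$, so $\|F_k\|^2\lesssim\sum_{\gamma\in\Gamma_k}[F_k](\gamma)^2$. Apply Lemma \ref{local}(b) to $U_k$ on the disks where $\theta_k$ is constant, and to $F_k$ on the finitely many others. We obtain
\[
\|f\|^2\lesssim\|\sr_\Gamma f\|^2+\int_K[f]^2\omega
\]
for a fixed compact set $K\subset X$. Restriction to $K$ is a compact operator by Montel's theorem. Hence $\sr_\Gamma$ has closed range and finite-dimensional kernel.

Given data $a\in\ell^2(\Gamma)$, let $F_k\in\sh_k$ agree with $a$ on $\Gamma\cap\Gamma_k$ and vanish on the rest of $\Gamma_k$. Let $U$ be the solution of minimal norm of $\dbar U=\sum_k\dbar\theta_k\wedge F_kdz$ on $X$. Then
\[
f=\sum_k\theta_kF_k\,dz-U\in\sh\quad\text{and}\quad\sr_\Gamma f=a-U|_\Gamma.
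\]
The form $U$ is holomorphic on the disks $B_\gamma(\frac12)$, $\gamma\in\Gamma$. So $\|U|_\Gamma\|\lesssim\|U\|$, and $\|U\|$ is controlled by the $L^2$ norms of the $F_k$ on the supports of the $d\theta_k$. Thus $a\mapsto U|_\Gamma$ is compact, and the range of $\sr_\Gamma$ has finite codimension.

\subsubsection{\sf Conclusion of the proof of Theorem \ref{main}}
Choose a finite set $S\subset\Gamma$ such that no nonzero vector orthogonal to the range of $\sr_\Gamma$ vanishes on $S$. Then $\sr_{\Gamma-S}$ is Fredholm with dense range, hence surjective. Choose a finite set $S'\subset X$ such that restriction to $S'$ is bijective on the finite-dimensional kernel of $\sr_{\Gamma-S}$. Then $(\Gamma-S)\cup S'$ is a complete interpolating sequence.
\qed

\subsection{Proof of the Corollary}
Take $Y=\p_1$, let $\rho$ be the spherical distance to $E$, and let $\vp=0$. Rotate the sphere so that a point of $E$ lies at $\infty$. A uniformly perfect set satisfies a uniform lower bound for its capacity density \cite{pom}. By Ancona's theorem \cite{anc}, this implies Hardy's inequality
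\[
\int|\nabla u|^2\ge c\int\frac{u^2}{\dist(z,E)^2}\qquad(u\in\sC_0^\infty(X))
\]
in the Euclidean metric. The left side is conformally invariant. Outside a fixed neighborhood of $\infty$, the integrand on the right is comparable to $u^2\omega$. Adding the inequalities obtained from two different points of $E$, we get \eqref{hyp}. The Corollary now follows from Theorem \ref{main}, \eqref{kernel} and the last assertion of Lemma \ref{dim-lem}.

If $E\subset\C$ and the resulting sequence contains $\infty$, that point can be moved slightly, since a small change of one vector preserves a Riesz basis. This gives the statement for $A^2(\C-E)$.
\qed

\end{document}
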